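\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mydef}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The Energy Landscape of the Ginzburg-Landau Functional on Point Clouds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
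The Ginzburg-Landau functional on a point cloud is known to $\Gamma$-converge to a weighted anisotropic perimeter. This determines the limit of its global minimizers, but not the traps and barriers that an algorithm meets. We prove that the whole landscape converges: in every degree, the persistent homology of the sublevel sets converges to that of the perimeter. Deep local minimizers therefore converge to local minimizers, min-max values converge to the volume spectrum, and the cutwidth of a random geometric graph converges to the Almgren-Pitts width. We then show that the limiting landscape gives the exact exponential rate of the relaxation time of the Glauber dynamics. This applies to point clouds at any fixed temperature, and to the nearest neighbour Ising model in dimensions $d\ge3$ at every temperature below the critical one.
\end{abstract}

\section{Introduction}

\subsection{Finite Dimensional Modeling}

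Graph based classification starts from data $\Psi_n=\{\xi_i\}_{i=1}^n\subset X\subset\mathbb R^d$ and weights
\[ W_{ij}=\eps_n^{-d}\,\eta\big((\xi_i-\xi_j)/\eps_n\big), \]
where the kernel $\eta$ need not be radial. A soft classifier $\mu:\Psi_n\to[0,1]$, with values $\mu_i=\mu(\xi_i)$, has the Ginzburg-Landau energy
\begin{equation}\label{eq:En}
\E_n(\mu)=\frac1{\eps_n n}\sum_iV(\mu_i)+\frac1{\eps_nn^2}\sum_{i,j}W_{ij}|\mu_i-\mu_j|^p .
\end{equation}
The potential $V$ vanishes at the hard labels $0$ and $1$. Building on \cite{AB,GTS}, Thorpe and Theil \cite{TT} proved for $p=1$ that $\E_n$ $\Gamma$-converges to a surface energy. Cristoferi and Thorpe \cite{CT} treated $p>1$. For graph cuts, later work improved the range of $\eps_n$ \cite{MP} and gave rates of convergence \cite{GMT}.

These theorems describe global minimizers. But $\E_n$ is not convex, and in practice classifiers are found by descent or thresholding \cite{BF,LL}, or are sampled from a Gibbs measure \cite{BLSZ}. To validate such methods one has to answer three further questions.
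\begin{enumerate}
\item[(Q1)] Which local minimizers of $\E_n$ survive as $n\to\infty$?
\item[(Q2)] Do the barriers between them, and the higher min-max values, have a limit?
\item[(Q3)] How long does an algorithm that updates one label at a time need to reach equilibrium?
\end{enumerate}
We show that the limiting surface energy answers all three.

\subsection{Example: Barriers Are Not Minima}

In general $\Gamma$-convergence gives no information on barriers. The functions $x^2+\sin^2(nx)$ $\Gamma$-converge to $x^2$, yet they have more and more wells of depth close to one. We must show that the randomness of a point cloud creates no such wells.

Nor can barriers be read off from the usual balanced cuts. Let $X$ be two equal discs joined by a thin neck. The best bisection cuts the neck and is cheap. However, a gradual change from the classifier $0$ to the classifier $1$ must at some moment bisect the left disc. Its cost stays bounded below as the neck narrows.

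\subsection{The Limiting Model}

For $p=1$ and data drawn from a density $\rho$, the limit found in \cite{TT} is finite only on indicator functions of sets of finite perimeter, where
\begin{equation}\label{eq:Einf}
\E_\infty(\mathbb I_A)=\int_{X\cap\partial^*A}\sigma(x,\nu_A)\,d\Hd,\qquad \sigma(x,\nu)=\rho(x)^2\int\eta(z)|z\cdot\nu|\,dz .
\end{equation}
Its simplest barrier is the \emph{width}
\begin{equation}\label{eq:width}
w=\inf\Big\{\sup_{t\in[0,1]}\E_\infty(\mathbb I_{A_t})\;:\;t\mapsto\mathbb I_{A_t}\text{ is continuous in }L^1,\ A_0=\emptyset,\ A_1=X\Big\}.
\end{equation}
This is the quantity from which Almgren and Pitts construct minimal hypersurfaces \cite{Alm,Pitts}.

Section~\ref{sec:main} states the results and Section~\ref{sec:prelim} collects background material. Section~\ref{sec:fill} shows that nearby classifiers can be joined at a small cost in energy, uniformly in $n$. Section~\ref{sec:land} deduces the convergence of the landscape, and Section~\ref{sec:relax} computes the relaxation time. The appendix verifies the hypotheses for point clouds and for the lattice.

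\section{Statement of Main Results and Assumptions}\label{sec:main}

We allow any number of classes. The labels take values in a compact convex subset $K$ of a finite dimensional normed space, and $\A\subset K$ is the finite set of hard labels. A \emph{surface energy} is a lower semicontinuous functional on $L^1(X;K)$ that is infinite outside $BV(X;\A)$ and has there the form
\[ \E_\infty(u)=\int_{J_u}\sigma(x,u^+,u^-,\nu_u)\,d\Hd,\qquad 0<c\le\sigma\le C . \]

\begin{mydef}\label{def:adm}
The sequence $\E_n$ in \eqref{eq:En} is admissible if the following hold.
\begin{enumerate}
\item $X\subset\mathbb R^d$, $d\ge2$, is open, bounded and connected with Lipschitz boundary. The probability measure $P$ on $X$ has a density bounded above and below by positive constants.
\item $\eps_n\to0$, and there are maps $T_n:X\to\Psi_n$ that push $P$ to the empirical measure and satisfy $\sup_x|T_n(x)-x|\le C\eps_n$.
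\item $\eta\ge0$ is even, bounded and compactly supported. The potential $V:K\to[0,\infty)$ is continuous with zero set $\A$, and $p\ge1$.
\item Identify $\mu$ with $\mu\circ T_n\in L^1(X;K)$. Then sequences with bounded energy are precompact, and $\E_n$ $\Gamma$-converges to a surface energy $\E_\infty$.
\end{enumerate}
\end{mydef}

By the \emph{standard model} we mean $K=[0,1]$ and $p=1$, with i.i.d.\ data and with $\rho,\eps_n,V,\eta$ as in \cite[Definition 2.1]{TT}. For $d\geq3$ the condition on $\eps_n$ reads $n\eps_n^d\gg\log n$. By \cite[Theorem 2.3]{TT} the standard model is almost surely admissible, with limit \eqref{eq:Einf}. In this model $\sup|T_n(x)-x|=o(\eps_n)$, the kernel is bounded below near the origin, and recovery sequences can be taken $\{0,1\}$-valued. For $p>1$, Condition 4 is the subject of \cite{CT}.

Let $Y_n$ be the set of functions $\mu\circ T_n$, let $Y_\infty=L^1(X;\A)$, and put $\eps_\infty=0$. All these spaces carry the norm $\|\cdot\|$ of $L^1(P)$. Fix a bounded, uniformly continuous $g:L^1(X;K)\to\mathbb R$, such as a fidelity or balance term. For $n\le\infty$ set
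\[ \F_n=\E_n+g,\qquad Z_n^t=\{u\in Y_n:\F_n(u)\le t\}. \]
The persistence diagram in degree $j$ records the levels $t$ at which the reduced homology classes of $Z_n^t$, with coefficients in a field, are born and die \cite{CSGO}. In degree $0$ it lists the wells and the heights at which they merge.

\begin{theorem}\label{thm:land}
Let $\E_n$ be admissible. For all $k\in\mathbb N$, $a\in\mathbb R$ and $\delta>0$ there exist $\theta\in(0,\delta)$ and $n_0$ such that the following hold for all $n_0\le n,n'\le\infty$, all $t\le a$, and every finite simplicial complex $\Sigma$ of dimension at most $k$.
\begin{enumerate}
\item Existence: every continuous $\phi:\Sigma\to Z_n^t$ is within uniform distance $\theta$ of a continuous $\psi:\Sigma\to Z_{n'}^{t+\theta}$.
\item Uniqueness: two continuous maps $\Sigma\to Z_n^t$ within uniform distance $2\theta$ of each other are homotopic in $Z_n^{t+\delta}$.
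\end{enumerate}
Consequently, for every $a$ and in every degree, the persistence diagram of $\min(\F_n,a)$ on $Y_n$ converges in the bottleneck distance to that of $\min(\F_\infty,a)$ on $Y_\infty$.
\end{theorem}

The \emph{escape height} of $\mu\in Y_n$ is the infimum of $\max\F_n-\F_n(\mu)$ over paths from $\mu$ to a point of strictly lower energy.

\begin{corollary}\label{cor:local}
Let $\mu_n$ have bounded energies and escape heights bounded away from zero. Then $\mu_n$ is precompact. Along every convergent subsequence, the limit $u$ is an $L^1$-local minimizer of $\F_\infty$ and $\F_n(\mu_n)\to\F_\infty(u)$.
\end{corollary}

For the next result let $K=[0,1]$ and $\A=\{0,1\}$. A \emph{$j$-sweepout} is a continuous map $\phi:\Sigma\to Y_n$ with $\phi(-y)=1-\phi(y)$. Here $\Sigma$ is a finite $j$-dimensional complex with a free simplicial involution $y\mapsto-y$, whose class in $H^1(\Sigma/\mathbb Z_2;\mathbb Z_2)$ has nonzero $j$-th power. Let $\omega_j(\E_n)$ be the infimum of $\sup\E_n\circ\phi$ over $j$-sweepouts. The \emph{cutwidth} $\mathrm{cw}_n$ is the minimum, over all orderings of $\Psi_n$, of $\max_l\sum_{i\le l<j}W_{ij}$.

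\begin{corollary}\label{cor:width}
\begin{enumerate}
\item If $\E_n$ is admissible and $V(1-t)=V(t)$, then $\omega_j(\E_n)\to\omega_j(\E_\infty)$ for every $j$.
\item In the standard model, $2\,\mathrm{cw}_n/(\eps_nn^2)\to w$ almost surely.
\end{enumerate}
\end{corollary}

\subsection{The Relaxation Time}

We now take hard labels $\mu\in\{0,1\}^{\Psi_n}$ and a ferromagnetic Gibbs measure
\begin{equation}\label{eq:gibbs}
\pi_n(\mu)\propto\exp\Big(-\sum_{i<j}J_{ij}|\mu_i-\mu_j|+\sum_ih_i\mu_i\Big),\qquad J_{ij}=J_{ji}\ge0 .
\end{equation}
The Glauber dynamics resamples each label at rate one from its conditional law. Its relaxation time $\trel$ is the inverse of its spectral gap.

\begin{mydef}\label{def:spin}
The sequence $\pi_n$ is admissible if Conditions 1 and 2 of Definition~\ref{def:adm} hold, together with the following.
\begin{enumerate}
\item[(a)] $J_{ij}=0$ when $|\xi_i-\xi_j|>R\eps_n$, and $|h_i|+\sum_jJ_{ij}\le Cb_n$, where $b_n\ge1$.
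\item[(b)] The law of $\mu\circ T_n$ satisfies a large deviation principle with speed $s_n=b_nn\eps_n$ on $L^\infty(X;[0,1])$ with the weak-$*$ topology.
\item[(c)] For some $m\in(0,1]$, the rate function is finite only on the profiles $\frac12+\frac m2(\mathbb I_A-\mathbb I_{X\setminus A})$. We write its value there as $I(A)$. The perimeter of $A$ in $X$ is bounded on each sublevel set of $I$.
\end{enumerate}
\end{mydef}

Let $c(A,B)$ be the infimum of $\sup_tI(A_t)$ over $L^1$-continuous paths from $A$ to $B$. The \emph{depth} of $I$ is
\[ D(I)=\sup\{c(A,A_*)-I(A):I(A)<\infty,\ I(A_*)=0\}. \]

\begin{theorem}\label{thm:relax}
If $\pi_n$ is admissible then $\limsup_ns_n^{-1}\log\trel\le D(I)$. If moreover $I=\F_\infty-\min\F_\infty$, where $\F_\infty=\E_\infty+g$ and $\E_\infty$ is a surface energy, then
\[ \lim_{n\to\infty}s_n^{-1}\log\trel=D(I), \]
and $D(I)=w$ when $g=0$. The same statements hold for the total variation mixing time.
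\end{theorem}

\begin{corollary}\label{cor:cloud}
In the standard model let $g(u)=\int\zeta u\,dP$ with $\zeta\in L^\infty$. Let $\pi_n\propto e^{-s_n\F_n}$ on hard labels, where $s_n\gg n\eps_n\log(1/\eps_n)$. Then $s_n^{-1}\log\trel\to D(\F_\infty-\min\F_\infty)$ almost surely. In particular, the Ising model with couplings $\eta((\xi_i-\xi_j)/\eps_n)$ at any fixed inverse temperature $\beta>0$ satisfies
\[ \log\trel=(w+o(1))\,\beta n^2\eps_n^{d+1}. \]
\end{corollary}

\begin{corollary}\label{cor:lattice}
Consider the nearest neighbour Ising model on $\{1,\dots,L\}^d$ with $d\ge3$ and $\beta>\beta_c$. With free boundary conditions, $L^{1-d}\log\trel$ converges to the width \eqref{eq:width} of the unit cube for the Ising surface tension. With plus boundary conditions it converges to $0$.
\end{corollary}

\subsection{Comments on the Main Results}

\paragraph*{Min-max values.}
For radial $\eta$ and smooth $X$ and $\rho$, the energy $\E_\infty$ is a multiple of area in the metric $\rho^{4/(d-1)}dx^2$. The numbers $\omega_j(\E_\infty)$ are then the volume spectrum of Gromov and Guth \cite{Guth,LMN}. The closest earlier result is Dey's theorem \cite{Dey}, completing \cite{GG}, that the min-max values of the scalar Allen-Cahn energy converge to the volume spectrum. Fractional perimeters are studied in \cite{FS} and convex functionals in \cite{DM}. The papers \cite{KS,JS} use $\Gamma$-convergence to approximate a given local minimizer or saddle. Theorem~\ref{thm:land} needs no regularity theory for minimal surfaces and no ordering of the labels.

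\paragraph*{Cutwidth.}
For random geometric graphs the order of magnitude of the cutwidth was found in \cite{Pen,DPPS}. M\"uller and Penrose \cite{MP} found the limit of the minimum bisection and suggested treating the other layout problems. As the example of the two discs shows, the cutwidth has in general a different limit.

\paragraph*{Relaxation times.}
For a fixed finite landscape at vanishing temperature, the depth formula is due to Holley and Stroock \cite{HS}. In Theorem~\ref{thm:relax} the entropy can be of larger order than $s_n$. For the planar Ising model, the analogue of Corollary~\ref{cor:lattice} was proved in \cite{Mar94,CGMS}. For $d\ge3$ the order $L^{d-1}$ with free boundary is classical \cite{Tho,Mar99}, and a smaller bound with plus boundary is known at very low temperature \cite{Sug}. To our knowledge neither the free boundary limit, nor the plus boundary statement up to $\beta_c$, was known.

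\paragraph*{Methods.}
Section~\ref{sec:fill} combines De Giorgi's choice of a good slice with a cell by cell interpolation in the spirit of \cite{Alm,Pitts}. We interpolate towards a Moreau-Yosida minimizer, which makes the estimates uniform in $n$. Section~\ref{sec:relax} uses the canonical path bound of \cite{Mar99,BKMP} and a convexity argument in the manner of \cite{LML}. Its main new step is Lemma~\ref{lem:crit}.

\paragraph*{What is not proved.}
We prove convergence of min-max values, not of the saddle points themselves. On point clouds we verify Definition~\ref{def:spin} only at the temperatures of Corollary~\ref{cor:cloud}.

\section{Preliminary Material}\label{sec:prelim}

\subsection{Notation}

Constants $c,C$ do not depend on $n$. We often drop the index from $\eps_n,b_n,s_n,\pi_n$. Choose $R$ so that $\eta$ vanishes outside $B(0,R)$. Condition 2 gives, for every set $B$,
\begin{equation}\label{eq:count}
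\#(\Psi_n\cap B)\le Cn\,|\{x:\dist(x,B)\le C\eps\}| .
\end{equation}
Hence $n\eps^d\ge c$ and $\sum_jW_{ij}\le Cn$. So changing $\mu$ at one point changes $\E_n$ by at most $C/(n\eps)\le C\eps^{d-1}$. It also follows that $\log(bn)=o(s)$.

A \emph{grid of mesh} $r\in[\eps,1]$ is a translate of the standard partition of $\mathbb R^d$ into cubes of side $r$. Let $\G$ be the union of their faces, and $\G_n$ the set of data points within $R\eps$ of $\G$. The \emph{grid order} lists the data cube by cube, and within each cube by the first coordinate. From \eqref{eq:count} we obtain two facts.
\begin{enumerate}
\item[(G1)] $\#\G_n\le Cn\eps/r$. For a uniformly random translation, each data point lies in $\G_n$ with probability at most $C\eps/r$.
\item[(G2)] Let $S$ be an initial segment of the grid order, and let $\xi_i\in S$ and $\xi_j\notin S$ be within distance $R\eps$. If they lie in different cubes, both belong to $\G_n$. Otherwise $\xi_i$ belongs to a set of at most $Cn\eps r^{d-1}$ points that depends only on $S$.
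\end{enumerate}

\subsection{$\Gamma$-Convergence}

\begin{lemma}\label{lem:epi}
For all $a$ and $\theta>0$ there is $n_0$ with the following property. If $n_0\le n,n'\le\infty$ and $u\in Z_n^a$, then some $v\in Y_{n'}$ satisfies $\|u-v\|\le\theta$ and $\F_{n'}(v)\le\F_n(u)+\theta$. In the standard model $v$ can be taken $\{0,1\}$-valued.
\end{lemma}

\begin{proof}
It suffices to treat the cases $n'=\infty$ and $n=\infty$. Take a sequence of counterexamples $u_l$, with the finite index tending to infinity. A subsequence converges to some $u$, by Condition 4 in the first case and by compactness in $BV$ in the second. By the liminf inequality or by lower semicontinuity, $\F_\infty(u)$ is at most the lower limit of the energies of $u_l$. In the first case $v=u$ gives a contradiction. In the second case a recovery sequence for $u$ does.
\end{proof}

\subsection{Glauber Dynamics}

Let $\pi'$ be of the form \eqref{eq:gibbs} with an arbitrary field. Its Dirichlet form is
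\[ \D_{\pi'}(f)=\sum_{\{\mu,\mu'\}}\frac{\pi'(\mu)\pi'(\mu')}{\pi'(\mu)+\pi'(\mu')}\big(f(\mu)-f(\mu')\big)^2, \]
where the sum is over pairs that differ at one point. Each coefficient lies between $\frac12\min(\pi'(\mu),\pi'(\mu'))$ and $\min(\pi'(\mu),\pi'(\mu'))$.

We use the following standard facts \cite{Mar99}. The measure $\pi'$ satisfies the FKG inequality. Its conditional laws increase with the boundary condition. The dynamics increases with the initial state and with the field. At time $t$, its total variation distance from equilibrium is at most $(\min\pi')^{-1/2}e^{-t\gap(\pi')}$. If the field is $O(b)$ then $\log(1/\min\pi')\le Cbn=e^{o(s)}$, so the mixing and relaxation times agree up to a factor $e^{o(s)}$.

The gap has an increasing eigenfunction. Indeed, increasing functions span all functions, so one of them has a nonzero projection on the eigenspace of the gap. That projection is a limit of rescaled and centred evolutions of the function, so it is increasing.

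For $U\subset\Psi_n$ let $\Pi_U$ denote conditional expectation given the labels outside $U$. Suppose that $U$ has an ordering in which the total coupling between each initial segment and the rest of $U$ is at most $\chi$. The canonical path bound \cite{Mar99,BKMP} then gives
\begin{equation}\label{eq:paths}
\|f-\Pi_Uf\|_{L^2(\pi')}^2\le2ne^{2\chi}\,\D_{\pi'}(f).
\end{equation}
To see this, condition on the labels outside $U$, and pass from $\mu$ to $\mu'$ by changing labels in the given order. If $\mu''$ is on this path and $\mu'''$ is the complementary splice of $\mu$ and $\mu'$, then $\pi'(\mu)\pi'(\mu')\le e^{2\chi}\pi'(\mu'')\pi'(\mu''')$, whatever the field. At each step, $\mu''$ and $\mu'''$ determine $\mu$ and $\mu'$. Now sum and use the Cauchy-Schwarz inequality along the path.

\section{The Filling Property}\label{sec:fill}

Each grid defines a \emph{sweep} $(\vartheta_t)_{t\in[0,1]}$ from $\vartheta_0=0$ to $\vartheta_1=1$. For $n<\infty$ we raise the values $\vartheta_t(\xi_i)$ linearly from $0$ to $1$, one point at a time, in the grid order. For $n=\infty$ we let $\vartheta_t=\mathbb I_{U_t}$, where $U_t$ fills the cubes one after another with a moving hyperplane $\{x_1=\text{const}\}$. Put
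\[ u\#_tv=(1-\vartheta_t)u+\vartheta_tv . \]
This belongs to $Y_n$ and is continuous in $(u,v,t)$.

\begin{lemma}\label{lem:sweep}
Let $n\le\infty$ and $\eps_n\le r\le1$ with $r>0$. Let $F\ge0$ be a function on $\Psi_n$, or $F\in BV(X)$ if $n=\infty$. There is a grid of mesh $r$ such that, for all $t$ and all $u,v\in Y_n$ of finite energy with $|u-v|\le F$,
\[ \E_n(u\#_tv)+\E_n(v\#_tu)\le\E_n(u)+\E_n(v)+C\big(r^{d-1}+\|F\|/r\big). \]
\end{lemma}

\begin{proof}
Let $n<\infty$. At most one point has $0<\vartheta_t<1$. At a cost $C\eps^{d-1}\le Cr^{d-1}$ we may therefore assume that $\vartheta_t=\mathbb I_S$ for an initial segment $S$. The potential terms on the two sides then agree. So do the terms of pairs that are not separated by $S$. For $\xi_i\in S$ and $\xi_j\notin S$, boundedness of $K$ gives
\[ |v_i-u_j|^p+|u_i-v_j|^p-|u_i-u_j|^p-|v_i-v_j|^p\le C|u_i-v_i| . \]
By (G2) and $\sum_jW_{ij}\le Cn$, the excess is at most
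\[ Cr^{d-1}+\frac{C}{n\eps}\sum_{\xi_i\in\G_n}F(\xi_i). \]
By (G1), the average of the last term over translations is at most $C\|F\|/r$.

Let $n=\infty$. The two sides differ only on $X\cap\partial U_t$, and only where the traces of $u$ and $v$ differ. As $\A$ is finite and $\sigma$ is bounded, the excess is at most
\[ C\int_{X\cap\partial U_t}\big(|u^+-v^+|+|u^--v^-|\big)\,d\Hd . \]
The part of $\partial U_t$ outside $\G$ has area at most $r^{d-1}$. For almost every translation, both traces of $F$ on $\G$ agree with $F$. By Fubini's theorem, the average of $\int_{X\cap\G}F\,d\Hd$ over translations is at most $C\|F\|/r$.
\end{proof}

\begin{proposition}\label{prop:fill}
For all $k$ and $a$ there is a constant $C$ such that the following holds for every $n\le\infty$. Let $\Sigma$ be a locally finite simplicial complex of dimension at most $k$, whose vertices are labelled by elements of $Y_n$ with $\E_n\le a$. For a simplex $\tau$, let $e_\tau$ be the largest energy of its labels and $\theta_\tau$ their diameter. Assume $\theta_\tau\le1$ for all $\tau$. Then the labelling extends to a continuous map $\psi:\Sigma\to Y_n$ such that, for $y\in\tau$ and any label $u_0$ of $\tau$,
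\begin{equation}\label{eq:fill}
\|\psi(y)-u_0\|\le C\theta_\tau^{4^{-k}},\qquad\E_n(\psi(y))\le e_\tau+C\big(\theta_\tau^{4^{-k}}+\eps_n^{d-1}\big).
\end{equation}
\end{proposition}

\begin{proof}
We extend over the skeleta. On each $j$-simplex $\tau$ we prove \eqref{eq:fill} with exponent $4^{-j}$. We also find a function $F_\tau$, as in Lemma~\ref{lem:sweep}, with $|\psi(y)-u_0|\le F_\tau$ pointwise for all $y\in\tau$ and $\|F_\tau\|\le C\theta_\tau^{4^{-j}}$. Adding the differences of the labels to $F_\tau$ shows that the choice of $u_0$ does not matter. The case $j=0$ is trivial, and if $\theta_\tau=0$ we take $\psi$ constant on $\tau$.

Let $\tau$ have dimension $j\ge1$ and put $\kappa=\theta_\tau^{4^{-(j-1)}}$. Adding up the functions attached to the faces, we obtain $F$ with $\|F\|\le C\kappa$ and $|\psi(y)-u_0|\le F$ for $y\in\partial\tau$. Let $v$ minimize
\[ \E_n(v)+\kappa^{-1/2}\|v-u_0\| \]
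over $Y_n$. A minimizer exists by compactness and lower semicontinuity. Comparison with $u_0$ gives $\|v-u_0\|\le a\kappa^{1/2}$. Set $F_\tau=F+|v-u_0|$, so that $\|F_\tau\|\le C\kappa^{1/2}$.

Apply Lemma~\ref{lem:sweep} with $F_\tau$ and $r=\max(\kappa^{1/4},\eps_n)$. Regard $\tau$ as the cone over $\partial\tau$ and define
\[ \psi(y,t)=\psi(y)\#_tv,\qquad y\in\partial\tau,\ t\in[0,1]. \]
This is continuous, equals $v$ at the apex, and satisfies $|\psi(y,t)-u_0|\le F_\tau$.

Write $u=\psi(y)$. The complementary splice $v\#_tu$ lies pointwise between $v$ and $u$. Hence $\|v\#_tu-u_0\|\le\|v-u_0\|+C\kappa$, and the minimality of $v$ gives
\[ \E_n(v\#_tu)\ge\E_n(v)-C\kappa^{1/2}. \]
Since $|u-v|\le F_\tau$, Lemma~\ref{lem:sweep} now yields
\[ \E_n(u\#_tv)\le\E_n(u)+C\big(\kappa^{1/2}+r^{d-1}+\kappa^{1/2}/r\big)\le\E_n(u)+C\big(\kappa^{1/4}+\eps_n^{d-1}\big). \]
This closes the induction.
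\end{proof}

\begin{remark}\label{rem:fill}
(a) Suppose that $\E_n(1-u)=\E_n(u)$ and that the labelling is equivariant for a free simplicial involution. Then $\psi$ can be chosen equivariant: fill one simplex in each orbit and extend by symmetry.

(b) Let $k=1$ and $n<\infty$, and suppose the labels are $\A$-valued. We may then let $v$ minimize among $\A$-valued functions. Both splices are $\A$-valued whenever $\vartheta_t$ is an indicator function. So adjacent labels are joined by a sequence of $\A$-valued functions that obey \eqref{eq:fill} and change at one point at a time.
\end{remark}

\section{Convergence of the Landscape}\label{sec:land}

Since $g$ is bounded and uniformly continuous, Proposition~\ref{prop:fill} has the following consequence. If the labels lie in $Z_n^t$ with $t\le a+1$, and all $\theta_\tau\le\theta$, then $\psi$ takes values in $Z_n^{t+\delta}$. Here $\delta\to0$ as $\theta\to0$ and $n\to\infty$, uniformly in $\Sigma$ and $t$.

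\begin{proof}[Proof of Theorem~\ref{thm:land}]
\emph{Uniqueness.} Let $\phi_0,\phi_1:\Sigma\to Z_n^t$ be within distance $2\theta$. Choose a fine, locally finite triangulation of $\Sigma\times(0,1)$ whose mesh tends to zero at both ends. Label a vertex $(y,z)$ by $\phi_0(y)$ if $z\le\frac12$, and by $\phi_1(y)$ otherwise. Then $\theta_\tau\le3\theta$ for all $\tau$, and $\theta_\tau\to0$ at both ends.

Proposition~\ref{prop:fill}, in dimension $k+1$, gives a map into $Z_n^{t+\delta}$ once $\theta$ is small and $n$ is large. By the first bound in \eqref{eq:fill}, this map extends continuously by $\phi_0$ and $\phi_1$ at the two ends. We now fix $\theta$.

\emph{Existence.} Let $\theta'>0$. Subdivide $\Sigma$ so that $\phi$ oscillates by at most $\theta'$ on each simplex. By Lemma~\ref{lem:epi}, for large $n,n'$ we can label each vertex $y$ by an element of $Z_{n'}^{t+\theta'}$ within $\theta'$ of $\phi(y)$. Then $\theta_\tau\le3\theta'$. Proposition~\ref{prop:fill} gives the required $\psi$ if $\theta'$ is small enough and $n_0$ is large enough.

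\emph{Persistence.} Fix a degree $j$, and use the two statements with $k=j+1$ and with $a+4\delta$ in place of $a$. Every class in $\tilde H_j(Z_n^t)$ has the form $\phi_*z$, where $\phi$ is defined on a finite complex of dimension at most $j$. Send this class to $\psi_*z\in\tilde H_j(Z_{n'}^{t+2\delta})$, where $\psi$ is given by the existence statement.

Two choices of $\psi$ are within $2\theta$, so they are homotopic in $Z_{n'}^{t+2\delta}$. If two representatives give the same class, they extend to one map on a finite complex of dimension at most $j+1$ in which they are homologous. Approximating that map shows that their images agree. So we have well defined linear maps, which commute with the inclusions of sublevel sets. By the uniqueness statement, going from $n$ to $n'$ and back gives the map induced by $Z_n^t\subset Z_n^{t+4\delta}$.

At levels $t\ge a$, the sublevel sets of $\min(\F_n,a)$ equal $Y_n$, which a sweep contracts to a point. There we use the zero map. The two persistence modules are thus $2\delta$-interleaved. For finite $n$, the function $\F_n$ is continuous on a topological ball, so the maps between distinct levels have finite rank. The interleavings pass this property to $n=\infty$. The algebraic stability theorem \cite{CSGO} now bounds the bottleneck distance by $2\delta$.
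\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Precompactness follows from Condition 4. Let the escape heights exceed $\delta$, and apply the uniqueness statement with $\Sigma$ a point. For large $n$, any element of lower energy within $2\theta$ of $\mu_n$ could be reached by climbing at most $\delta$. So $\mu_n$ minimizes $\F_n$ in its ball of radius $2\theta$.

If $\mu_n\to u$ and $\|v-u\|<2\theta$, a recovery sequence for $v$ gives
\[ \F_\infty(u)\le\liminf\F_n(\mu_n)\le\limsup\F_n(\mu_n)\le\F_\infty(v). \]
Thus $u$ is a local minimizer. Taking $v=u$ shows that the energies converge.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:width}]
1. The sets $\{\sum_{i=0}^jy_ix_1^i>0\}$ with $y\in S^j$ form a sweepout, so $\omega_j(\E_\infty)<\infty$. In the proof of existence, choose the labels equivariantly and use Remark~\ref{rem:fill}(a). This transfers $j$-sweepouts from $Y_\infty$ to $Y_n$ and back, with a loss that tends to zero.

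2. For $S\subset\Psi_n$ write $\Cut(S)=\E_n(\mathbb I_S)$. Then $c_n=2\,\mathrm{cw}_n/(\eps_nn^2)$ is the minimum over orderings of the largest cut of an initial segment. The segments of an optimal ordering lead from $0$ to $1$ in steps of length $1/n$. Along any subsequence on which $c_n$ is bounded, transfer the intermediate segments to $Y_\infty$ by Lemma~\ref{lem:epi}, and join them by Proposition~\ref{prop:fill}. This gives $w\le\liminf c_n$.

Conversely, sample a nearly optimal path in \eqref{eq:width} finely, and transfer the intermediate samples to hard labels by Lemma~\ref{lem:epi}. For every $\delta>0$ and large $n$, Remark~\ref{rem:fill}(b) gives sets $\emptyset=S_0,\dots,S_q=\Psi_n$ with
\[ |S_i\setminus S_{i-1}|\le1,\qquad\Cut(S_i)\le w+\delta . \]
It remains to make them nested, for which we use the argument of Bienstock and Seymour \cite{BS}. Among all such sequences of this length, minimize $\sum\Cut(S_i)$, and subject to this minimize $\sum|S_i|$.

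Replacing $S_i$ by $S_{i-1}\cup S_i$ preserves the condition on the steps, so $\Cut(S_{i-1}\cup S_i)\ge\Cut(S_i)$. By submodularity, $\Cut(S_{i-1}\cap S_i)\le\Cut(S_{i-1})$. Replacing $S_{i-1}$ by $S_{i-1}\cap S_i$ also preserves the condition on the steps, so minimality forces $S_{i-1}\subset S_i$. The sets therefore define an ordering, and $c_n\le w+\delta$.
\end{proof}

\section{The Relaxation Time}\label{sec:relax}

For the upper bound we tilt $\pi$ towards each set on a good path, show that the tilted measures relax quickly, and compare them with $\pi$.

Let $\pi'$ be obtained from $\pi$ by adding any field, and let $Q$ be the set of data points in a cube of a grid. Denote by $M_Q^+$ and $M_Q^-$ the expectations of $\sum_{\xi_i\in Q}\mu_i$ under $\pi'$, given that all labels outside $Q$ equal $1$ and $0$ respectively.

\begin{lemma}\label{lem:crit}
For every $\delta>0$ there is $\theta>0$ with the following property. Fix a grid of mesh $r'\le\theta$. If $n$ is large and $\sum_Q(M_Q^+-M_Q^-)\le\theta n$, then $\gap(\pi')\ge e^{-\delta s}$.
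\end{lemma}

\begin{proof}
Choose $r$, and then $\theta\le r$, so that $C(r^{d-1}+\sqrt\theta/r)\le\delta/2$ for each of the constants $C$ below. Suppose that $\gamma=\gap(\pi')<e^{-\delta s}$, and let $f$ be an increasing eigenfunction.

\emph{Step 1: two metastable states.} Let $f_+$ and $f_-$ be the positive and negative parts of $f$, each normalized in $L^2(\pi')$. Testing the eigenvalue equation with $f_\pm$ gives $\D_{\pi'}(f_\pm)\le\gamma$. The probability measures $\pi_\pm=f_\pm^2\pi'$ have disjoint supports. By the FKG inequality, $\pi_+$ stochastically dominates $\pi'$, which dominates $\pi_-$.

Resampling the labels in $U$ turns $\pi_\pm$ into the measure $\pi_\pm\Pi_U$ with density $\Pi_U(f_\pm^2)$. With norms taken with respect to $\pi'$,
\[ \|f_\pm^2-\Pi_U(f_\pm^2)\|_1\le2\|f_\pm-\Pi_Uf_\pm\|_2+\|f_\pm-\Pi_Uf_\pm\|_2^2\le3\|f_\pm-\Pi_Uf_\pm\|_2 . \]
Hence, by \eqref{eq:paths},
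\begin{equation}\label{eq:meta}
\|\pi_\pm-\pi_\pm\Pi_U\|_{\ell^1}\le3\,(2ne^{2\chi}\gamma)^{1/2}.
\end{equation}

\emph{Step 2: the two states nearly agree.} For $U=Q$, fact (G2) gives $\chi\le Cs(r')^{d-1}$, so the right side of \eqref{eq:meta} tends to zero. The number of cubes is fixed. By monotonicity in the boundary condition,
\[ \pi_+\Big(\sum_i\mu_i\Big)-\pi_-\Big(\sum_i\mu_i\Big)\le\sum_Q(M_Q^+-M_Q^-)+o(n)\le2\theta n . \]
Couple $\mu^+\sim\pi_+$ and $\mu^-\sim\pi_-$ so that $\mu^+\ge\mu^-$. The expected number of points where they differ is then at most $2\theta n$.

\emph{Step 3: the two states can be merged.} Now take a grid of mesh $r$. By (G1) and Markov's inequality, it can be translated so that, with probability at least $\frac12$, the two labellings differ at no more than $\ell=C\theta n\eps/r$ points of $\G_n$. The number $N$ of subsets of $\G_n$ with at most $\ell$ elements satisfies
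\[ \log N\le\ell\log(1/\theta)+\theta\,\#\G_n\le Cs\sqrt\theta/r . \]
So there is a fixed $B\subset\G_n$, with $\#B\le\ell$, that is the set of disagreements in $\G_n$ with probability at least $1/(2N)$.

Let $U=(\Psi_n\setminus\G_n)\cup B$. On the event just described, $\mu^+$ and $\mu^-$ agree outside $U$, so we can resample $U$ identically in both. Therefore
\[ \|\pi_+\Pi_U-\pi_-\Pi_U\|_{\ell^1}\le2-1/N,\qquad\text{whereas}\qquad\|\pi_+-\pi_-\|_{\ell^1}=2 . \]
In the grid order, (G2) gives $\chi\le Csr^{d-1}+Cb\ell\le Cs(r^{d-1}+\theta/r)$ for this $U$. By \eqref{eq:meta},
\[ \gamma\ge\frac{e^{-2\chi}}{72\,nN^2}\ge\frac{e^{-\delta s/2}}{72\,n}, \]
which is a contradiction for large $n$.
\end{proof}

For $A\subset X$ and $\lambda>0$, define
\[ H_A(u)=\int(\mathbb I_A-\mathbb I_{X\setminus A})\big(u-\tfrac12\big)\,dP,\qquad\pi^A\propto e^{\lambda sH_A(\mu\circ T_n)}\,\pi . \]
The tilt adds the field $\lambda b\eps\,\varsigma_i$ at $\xi_i$, where $\varsigma_i\in[-1,1]$ is the average of $\mathbb I_A-\mathbb I_{X\setminus A}$ over $T_n^{-1}(\xi_i)$.

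\begin{lemma}\label{lem:tilt}
For all $\delta,L>0$ there is a sequence $\lambda=\lambda_n>0$, taking finitely many values, with the following property. If $A$ has perimeter at most $L$ in $X$, then $\gap(\pi^A)\ge e^{-\delta s}$ for all large $n$.
\end{lemma}

\begin{proof}
Take $\theta$ from Lemma~\ref{lem:crit}, an integer $q\ge3/\theta$, a grid of mesh $r'\le\theta$, and a number $\kappa>0$. The last two are chosen below.

Let $\Phi_Q(\lambda)$ be the log-partition function of the model on $Q$ with field $h_i+\lambda b\eps$, with the couplings to the outside removed. It is convex, with slope between $0$ and $b\eps\,\#Q$. Hence the numbers
\[ \Delta_Q(\lambda)=\kappa^{-1}\big(\Phi_Q(\lambda+\kappa)-2\Phi_Q(\lambda)+\Phi_Q(\lambda-\kappa)\big)\ge0 \]
have sum at most $b\eps\,\#Q$ over $\lambda\in\kappa\mathbb Z$. So some $\lambda=\lambda_n\in\{\kappa,2\kappa,\dots,q\kappa\}$ satisfies
\[ \sum_Q\big(\Delta_Q(\lambda)+\Delta_Q(-\lambda)\big)\le b\eps n/q . \]

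Given $A$, let $\varsigma_Q=\pm1$ according to whether $A$ or its complement fills most of the cube of $Q$. The relative isoperimetric inequality applies in the interior cubes, and the cubes meeting $\partial X$ have total volume $O(r')$. So for large $n$,
\[ \sum_Q\sum_{\xi_i\in Q}|\varsigma_i-\varsigma_Q|\le C(L+1)r'n . \]

Consider $\pi^A$ on $Q$, with either constant boundary condition, and add a uniform field $tb\eps$. Its log-partition function is convex in $t$ and has derivative $b\eps M_Q^\pm$ at $t=0$. It differs from $\Phi_Q(\varsigma_Q\lambda+t)$ by at most
\[ e_Q=\sum_{\xi_i\in Q,\ \xi_j\notin Q}J_{ij}+\lambda b\eps\sum_{\xi_i\in Q}|\varsigma_i-\varsigma_Q| . \]
Bounding the derivatives by the difference quotients at $t=\pm\kappa$ gives
\[ b\eps\,(M_Q^+-M_Q^-)\le\Delta_Q(\varsigma_Q\lambda)+4e_Q/\kappa . \]
Sum over $Q$ and use (G1) to obtain
\[ \frac1n\sum_Q(M_Q^+-M_Q^-)\le\frac1q+C(L+1)qr'+\frac C{\kappa r'} . \]
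Choose $r'$ small and then $\kappa$ large, so that this is at most $\theta$. Lemma~\ref{lem:crit} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
We begin with the upper bound. Assume $D=D(I)<\infty$ and fix $\delta\in(0,1)$. We need only consider those $n$ for which $\gamma=\gap(\pi)\le e^{-3\delta s}$. Let $f$ be an increasing eigenfunction with $\pi(f)=0$ and $\pi(f^2)=1$, so that $\D_\pi(f)=\gamma$.

\emph{Step 1: a bound on $\|f\|_\infty$.} Apply Lemma~\ref{lem:tilt} to $A=X$ and $A=\emptyset$. At time $t=e^{2\delta s}$ the dynamics for $\pi^X$ is within $o(1)$ of equilibrium. It dominates the dynamics for $\pi$. Starting both from the constant labelling $1$ gives
\[ e^{-\gamma t}f(1)\le\pi^X(f)+o(1)\|f\|_\infty . \]
In the same way, $e^{-\gamma t}f(0)\ge\pi^\emptyset(f)-o(1)\|f\|_\infty$. Now $\gamma t\to0$ and $\|f\|_\infty=\max(f(1),-f(0))$. The densities of $\pi^X$ and $\pi^\emptyset$ with respect to $\pi$ are at most $e^{\lambda s}$. Hence there is a constant $M>0$ such that $\|f\|_\infty\le e^{Ms/3}$ for large $n$.

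\emph{Step 2: comparison with the tilted measures.} Let $L$ bound the perimeter of every set in $\{I\le M+D+1\}$, and of every splice of two such sets along a hyperplane. Apply Lemma~\ref{lem:tilt} again with this $L$. Treating its finitely many values separately, we may assume that $\lambda$ does not depend on $n$. Put
\[ I_\lambda(A)=\min_B\big\{I(B)+\lambda m\,P(A\triangle B)\big\}\le I(A). \]
On the profile of $B$, the function $H_A$ equals $\frac m2-mP(A\triangle B)$. Varadhan's lemma therefore gives
\begin{equation}\label{eq:dens}
\pi^A/\pi=\exp\Big(s\big[\lambda(H_A-\tfrac m2)+I_\lambda(A)+o(1)\big]\Big).
\end{equation}
Write $\varrho_n$ for any quantity that decays faster than every exponential in $s$. The rate function is infinite on the closed set $\{H_A\ge\frac m2+\frac\delta\lambda\}$, so this set has probability $\varrho_n$ under both $\pi$ and $\pi^A$. Outside it, \eqref{eq:dens} bounds the coefficients of $\D_{\pi^A}$ by $e^{s(I_\lambda(A)+2\delta)}$ times those of $\D_\pi$. By Step 1 the remaining pairs contribute $\varrho_n$. So for every $A$ of perimeter at most $L$, Lemma~\ref{lem:tilt} yields
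\begin{equation}\label{eq:var}
\Var_{\pi^A}(f)\le e^{s(I_\lambda(A)+3\delta)}\gamma+\varrho_n .
\end{equation}

\emph{Step 3: chaining.} Fix $A_*$ with $I(A_*)=0$ and put $\bar f=\pi^{A_*}(f)$. Let $I(A)\le M$, and let $B$ attain the minimum in $I_\lambda(A)$, so that $I(B)\le I_\lambda(A)$.

Pass from $A$ to $B$ by a moving hyperplane. Every intermediate set $A'$ has $A'\triangle B\subset A\triangle B$, and hence $I_\lambda(A')\le I_\lambda(A)$. Continue from $B$ to $A_*$ along a path on which $I\le I(B)+D+\delta$. Sampling the whole path gives sets $A=A_0,\dots,A_q=A_*$ of perimeter at most $L$, with
\[ I_\lambda(A_j)\le I_\lambda(A)+D+\delta,\qquad 2\lambda P(A_j\triangle A_{j+1})\le\delta . \]
The second bound implies $\pi^{A_{j+1}}\le e^{\delta s}\pi^{A_j}$, and therefore
\[ |\pi^{A_{j+1}}(f)-\pi^{A_j}(f)|^2\le e^{\delta s}\Var_{\pi^{A_j}}(f). \]
Since $q$ does not depend on $n$, \eqref{eq:var} gives
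\[ \pi^A\big((f-\bar f)^2\big)\le e^{s(I_\lambda(A)+D+6\delta)}\gamma+\varrho_n . \]
On the open set $O_A=\{H_A>\frac m2-\frac\delta\lambda\}$, \eqref{eq:dens} gives $\pi\le e^{s(2\delta-I_\lambda(A))}\pi^A$. Thus
\[ \pi\big((f-\bar f)^2\,\mathbb I_{O_A}\big)\le e^{s(D+8\delta)}\gamma+\varrho_n . \]

The set $O_A$ contains the profile of $A$, so finitely many of these sets cover the compact set $\{I\le M\}$. The complement of their union has probability at most $e^{-(M-o(1))s}$. By Step 1 it contributes $o(1)$ to $\pi((f-\bar f)^2)$. We conclude that
\[ 1=\Var_\pi(f)\le\pi\big((f-\bar f)^2\big)\le Ce^{s(D+8\delta)}\gamma+o(1). \]
As $\delta$ is arbitrary, the upper bound follows.

\emph{Step 4: the lower bound.} Let $I=\F_\infty-\min\F_\infty$. Since $\gap(\pi)\le n$, we may assume $D>0$. Take $A$, $A_*$ and $t$ with $I(A_*)=0$ and $I(A)<t<c(A,A_*)$. Let $Z=\{I\le t\}$, which is compact in $L^1$.

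By Proposition~\ref{prop:fill} with $n=\infty$ and $k=1$, there is $\theta>0$ such that no chain in $Z$ with steps shorter than $\theta$ joins $A$ to $A_*$. Let $Z_0$ consist of the sets that such chains reach from $A$, and let $Z_1=Z\setminus Z_0$. These are disjoint compact sets, and $A_*\in Z_1$. Their profiles are therefore at some distance $3\kappa>0$, in a fixed metric for the weak-$*$ topology.

Let $f$ be the indicator of the event that $\mu\circ T_n$ is within $3\kappa/2$ of $Z_0$. Changing one label moves $\mu\circ T_n$ by $o(1)$. So it can change $f$ only on the closed set $\{\dist(\cdot,Z)\ge\kappa\}$, where the rate function exceeds $t$. The large deviation bounds give
\[ \D_\pi(f)\le ne^{-(t-o(1))s},\qquad\Var_\pi(f)\ge e^{-(I(A)+o(1))s}. \]
Hence $\liminf s^{-1}\log\trel\ge t-I(A)$. Taking the supremum over $A$, $A_*$ and $t$ gives the lower bound $D$.

\emph{Step 5: the case $g=0$.} The minimizers are now $\emptyset$ and $X$. Taking $A=\emptyset$ and $A_*=X$ gives $D\ge w$. Let $A_t$ be a path from $\emptyset$ to $X$. Then $A\cap A_t$ joins $\emptyset$ to $A$, and $A\cup A_t$ joins $A$ to $X$. Both have energy at most $I(A)+I(A_t)$, so $D\le w$.
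\end{proof}

\appendix

\section{Proof of Corollary~\ref{cor:cloud}}

The measure has the form \eqref{eq:gibbs} with $b=s/(n\eps)$, $J_{ij}=2bW_{ij}/n$ and $|h_i|\le Cb\eps$. We verify the large deviation principle with $m=1$. As $g$ is weak-$*$ continuous, we may assume $g=0$. We first claim that, for every $\kappa>0$,
\begin{equation}\label{eq:entropy}
0\le\log\sum_\mu e^{-\kappa s\E_n(\mu)}=o(s).
\end{equation}

Choose $c_0$ so that $\eta\ge c$ on $B(0,c_0)$, and join data points at distance less than $c_0\eps$. Since $X$ is connected, any nonconstant hard labelling gives different labels to two data points at distance $o(\eps)$. These points have at least $cn\eps^d$ common neighbours, so the graph is $cn\eps^d$-edge-connected. By the Nash-Williams-Tutte theorem, it contains $q\ge cn\eps^d$ edge-disjoint spanning trees.

Every edge has coupling at least $J=cb/(n\eps^d)$, and $qJ\ge cb$. H\"older's inequality over the trees bounds the sum in \eqref{eq:entropy} by the partition function of a single tree with coupling $\kappa qJ$. This is at most $2(1+e^{-c\kappa b})^{n-1}$. Since $b\gg\log(1/\eps)$, its logarithm is eventually at most $1+n\eps=o(s)$. This proves \eqref{eq:entropy}.

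The large deviation lower bound now follows from \eqref{eq:entropy} with $\kappa=1$, using $\{0,1\}$-valued recovery sequences. For the upper bound, let $F$ be weak-$*$ closed, and let $e_n$ be the least energy of a hard labelling in $F$. Compactness and the liminf inequality give $\liminf e_n\ge\inf_F\E_\infty$. By \eqref{eq:entropy},
\[ \pi_n(F)\le e^{-(1-\kappa)se_n+o(s)}, \]
and we let $\kappa\to0$. So Theorem~\ref{thm:relax} applies.

The Ising model at inverse temperature $\beta$ corresponds to $s=\beta n^2\eps^{d+1}$. Then $b=\beta n\eps^d\gg\log n$, so the temperature condition holds. \qed

\section{Proof of Corollary~\ref{cor:lattice}}

Let $X$ be the unit cube, divided into $n=L^d$ equal cubes, and let $T_n$ map each of them to its centre. Take $\eps=1/L$ and $b=1$, so that $s=L^{d-1}$. A plus boundary condition is a bounded field at the boundary sites.

Conditions (b) and (c) of Definition~\ref{def:spin} are the surface order large deviation principles for the Ising model. The number $m$ is the spontaneous magnetization, and the surface tension $\sigma_\beta$ is a norm on $\mathbb R^d$. The rate functions are
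\[ I(A)=\int_{X\cap\partial^*A}\sigma_\beta(\nu)\,d\Hd\quad\text{(free boundary \cite{CP01})},\]
\[ I(A)=\int_{\partial^*(X\setminus A)}\sigma_\beta(\nu)\,d\Hd\quad\text{(plus boundary \cite{Bod99,CP00})}. \]
In the second formula the reduced boundary is taken in $\mathbb R^d$. These papers prove the principles for the coarse grained profile or phase partition, which implies the weak-$*$ form. They assume that $\beta$ exceeds the slab threshold and that the free and wired random cluster measures agree. Both assumptions hold for all $\beta>\beta_c$ by \cite{Bod05,Bod06}.

With free boundary, Theorem~\ref{thm:relax} gives the limit $w$. With plus boundary, the only minimizer is $A_*=X$. Intersect $X\setminus A$ with a receding half-space. Since $\sigma_\beta$ is convex, $I$ never exceeds its initial value along this path. So $D(I)=0$, and the upper bound in Theorem~\ref{thm:relax}, together with $\gap(\pi)\le n$, gives the limit $0$. \qed

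\end{document}
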